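\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ms}{\mathsf{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1:} \textit{(#2)}\quad}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{The Sharp Range of Initial Data for Singular Quasilinear SPDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how rough the initial condition of the equation $\partial_2U-a(U)\diamond\partial_1^2U+U=f$ may be, where $f$ is an enhanced forcing of class $C^{\alpha-2}$ and $\alpha\in(0,1)$. We prove global existence, uniqueness and continuous dependence, without any smallness assumption, for initial data in $L^p$ with $p\ge\frac{2-\alpha}{\alpha}$ and for distributional data of class $C^{-\beta}$ with $\beta<\frac{\alpha}{2-\alpha}$. Earlier pathwise theories for this equation require H\"older continuous data. Both ranges are sharp. In the setting of Raithel and Sauer, where $\alpha\in(\frac23,1)$, we exhibit two solutions with the same forcing, the same offline products and the same initial condition, which lies in $C^{-\alpha/(2-\alpha)}$ and in every $L^p$ with $p<\frac{2-\alpha}{\alpha}$.
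\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the admissible initial conditions for the $(1+1)$-dimensional problem
\begin{equation}\label{ivp}
\partial_2U-a(U)\diamond\partial_1^2U+U=f\quad\text{in }\R^2_+,\qquad U=U_{int}\quad\text{on }\partial\R^2_+ .
\end{equation}
Here $x_2$ is time, all data are periodic in $x_1$, the function $a$ takes values in $[\lambda,1]$ for some $\lambda>0$, and $f\in C^{\alpha-2}$ with $\alpha\in(0,1)$. Solutions are in general only of class $C^\alpha$. The product marked by $\diamond$ therefore has to be defined with the help of additional information on $f$.

Building on the rough path method of Otto and Weber \cite{OW}, Raithel and Sauer \cite[Theorem 2]{RS} solved \eqref{ivp} for $\alpha\in(\frac23,1)$, small $f$ and small $U_{int}\in C^\alpha$. Their solution is unique among small solutions that split in a prescribed way. Local theories were developed in \cite{BDH,FG} by paracontrolled calculus, and in \cite{GH,Ge,BHK,BGN} by regularity structures. The latter works reach rougher forcings, and \cite{BGN} also obtains global solutions for white noise by a reduction to It\^o calculus. Interior estimates for small solutions in the full subcritical range are proved in \cite{OSSW}. To our knowledge, every pathwise treatment of the quasilinear initial value problem assumes that $U_{int}$ has a positive H\"older exponent. For the semilinear generalized KPZ equation, the initial layer of a merely bounded datum, which is the scaling critical case, was treated recently by Sauer and Steele \cite{SS}. An $L^1$-theory is available for non-singular It\^o equations \cite{GeHo}.

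We show that \eqref{ivp} is well-posed strictly below the scaling critical space, and we locate the threshold. Let
\[
\beta_*:=\frac{\alpha}{2-\alpha},\qquad p_*:=\frac1{\beta_*}=\frac{2-\alpha}{\alpha},\qquad b(u):=\int_0^u\frac{\mathrm du'}{a(u')} .
\]
Theorem \ref{T1} gives a unique global solution, for data of any size, if $U_{int}\in L^p$ with $p\ge p_*$. It does the same if the initial value of $b(U)$ is a distribution of class $C^{-\beta}$ with $\beta<\beta_*$. In the range of \cite{RS} this includes all of $L^2$, and it allows $b(U)$ to start from spatial white noise. No splitting is required for uniqueness. Theorem \ref{T2} shows that uniqueness fails for $\beta=\beta_*$ and for every $p<p_*$.

The results are deterministic, and their scope is as follows. The forcing enters through a family of local expansions, which we call a driver. For $\alpha>\frac23$ the offline products of \cite{RS} define a driver, and our counterexample is of this kind. For $\alpha\le\frac23$ the multi-index models of \cite{OSSW} define drivers. As in that paper the model is an input; its stochastic construction, for noises on the plane, is the subject of \cite{LOTT}. For $\alpha\le\frac23$ we prove sharpness within the class of drivers, and we do not claim that the example comes from an additive forcing. Nor do we decide whether a typical random forcing allows rougher data.

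\paragraph{Our approach:} Multiplying \eqref{ivp} by $b'(U)$ formally gives
\[
\partial_2b(U)-\partial_1^2U=b'(U)(f-U),
\]
and the left-hand side generates an $L^1$-contraction. For a datum of class $C^{-\beta}$ one expects that, at time $t$, the solution changes by order one over the distance $\ell=t^{(1+\beta)/2}$. Then $b'(U)$ oscillates on the scale $\ell$ and can resonate with the part of $f$ on that scale, which has size $\ell^{\alpha-2}$. This is integrable at $t=0$ exactly when $\beta<\beta_*$.

To make this rigorous we cut time into intervals on which $U$ is almost constant at the parabolic scale. On each of them we subtract a paraproduct from $U$ and obtain a classical solution of a classical equation. Everything else is done with the maximum principle and $L^1$-duality. The counterexample realizes the resonance just described.

Several tools are borrowed. Defining solutions by a pointwise expansion goes back to Davie \cite{D}. Paraproducts built from local expansions appear in \cite{GIP,BH}, and nonlinear ones in \cite{FG}. Our interior estimate for a single solution is a variant of the main result of \cite{OSSW}. The doubling of variables is due to Kruzhkov \cite{Kru}, and the duality argument is classical for filtration equations \cite{V}. Preventing blow-up by comparison with solutions started from constants is an idea of Esquivel and Schwarzfischer \cite{ES}, also used in \cite{SS}.

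\subsection{Notation}

We use the metric $d(x,y)=\max\{|x_1-y_1|,|x_2-y_2|^{1/2}\}$ with open balls $B_r(x)$, and $B_r=B_r(0)$. The supremum norm is $\|\cdot\|$. For $\gamma>0$, $\|\cdot\|_\gamma$ and $[\cdot]_\gamma$ are the parabolic H\"older norm and seminorm. In degrees of polynomials and orders $|k|$ of derivatives, $x_2$ counts twice. \emph{Affine} means of degree at most one. \emph{Periodic} means $1$-periodic in $x_1$. We write $U(t)=U(\cdot,t)$ and take $L^p$-norms over one period. For $\beta\in(0,1)$, the space $C^{-\beta}$ consists of the periodic distributions $\mu=h'$ on $\R$ with
\[
\|\mu\|_{-\beta}:=\sup_{0<|x_1-y_1|\le1}\frac{|h(x_1)-h(y_1)|}{|x_1-y_1|^{1-\beta}}<\infty .
\]
We set $\varphi^r_x(y)=r^{-3}\varphi((y-x)_1/r,(y-x)_2/r^2)$. In estimates, $r\le1$ and $\varphi$ ranges over the test functions in $B_1$ with $C^4$-norm at most one. For two sets of data, $\delta X:=X_1-X_0$.

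Throughout, $a\in C^2(\R;[\lambda,1])$ has two bounded derivatives, so that $1\le b'\le\lambda^{-1}$. We use the classical parabolic theory freely: solvability, comparison, and the interior estimates of Schauder, De Giorgi--Nash--Moser and Krylov--Safonov \cite{Kr,Li}.

\section{Set-up and overview of our strategy}

\subsection{Definitions and tools}

Fix $\alpha\in(0,1)$ and $\kappa\in(2,2+\alpha]$. A driver prescribes the rough part of a solution near $x$ in terms of its value $u$ and its generalized slope $\nu$ at $x$. We write $\bu=(u,\nu)$.

\begin{definition}[Driver]\label{driver}
A \emph{driver} with constant $N\ge1$ is a pair of continuous functions
\[
F(x,y;\bu)=F^0(x,y;u)+\nu F^1(x,y;u),\qquad G(x,y;\bu),
\]
defined for $d(x,y)\le1$ and invariant under a common unit shift of $x_1,y_1$, with the following properties. Set
\begin{align*}
\bu'=(u',\nu')&:=\big(u+\nu(y-x)_1+F(x,y;\bu),\ \nu+G(x,y;\bu)\big),\\
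R(x,y,z;\bu)&:=F(x,z;\bu)-F(x,y;\bu)-G(x,y;\bu)(z-y)_1-F(y,z;\bu'),
\end{align*}
as well as $D:=d(x,y)+d(y,z)$ and $\ms:=(1+|\nu|)D$. Then, with weak derivatives,
\begin{align}
|\partial_u^kF^i(x,y;u)|&\le Nd^{\alpha+i}(x,y)&&\text{for }k\le2,\ i=0,1,\label{D1}\\
|R|+|\partial_uR|+(1+|\nu|)|\partial_\nu R|&\le Nd^\alpha(y,z)\,\ms^{\kappa-\alpha}&&\text{whenever }\ms\le1.\label{D2}
\end{align}
For two drivers, $\delta N$ is the best constant in \eqref{D1} for $\delta F^i$ and $k\le1$, and in \eqref{D2} for $|\delta R|$ alone.
\end{definition}

\begin{definition}[Solution]\label{sol}
Let $I$ be an open time interval. A continuous periodic function $U$ on $\R\times I$ is a \emph{solution on $I$} if there are locally bounded functions $\nu,\tilde\nu$ such that, with $F_x(y):=F(x,y;U(x),\nu(x))$ and
\[
S(x,y):=U(y)-U(x)-\nu(x)(y-x)_1-F_x(y),
\]
we have, locally uniformly,
\begin{equation}\label{exp}
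S(x,y)=\tfrac12\tilde\nu(x)(y-x)_1^2+\big(a(U(x))\tilde\nu(x)-U(x)\big)(y-x)_2+O(d^\kappa(x,y)).
\end{equation}
\end{definition}

The number $\nu(x)$ is the $y_1$-derivative of $U(y)-F^0(x,y;U(x))$ at $y=x$. Hence $\nu$ is determined by $U$, and it is measurable and periodic.

Call a driver \emph{smooth} if $\partial_u^kF^i$, $k\le2$, have bounded derivatives of all orders in $(x,y)$. For such a driver, a function $U\in C^\kappa_{loc}$ is a solution if and only if
\begin{equation}\label{classical}
\partial_2U-a(U)\partial_1^2U+U=\big(\partial_{y_2}-a(U)\partial_{y_1}^2\big)F(x,x;U,\nu),\qquad \nu=\partial_1U-\partial_{y_1}F^0(x,x;U).
\end{equation}
The right-hand side is the forcing together with its counterterm. It has the form $h_0(x,U)+h_1(x,U)\partial_1U$ with bounded Lipschitz $h_0,h_1$. So \eqref{classical} has global classical solutions for regular data, and they obey the comparison principle. A driver is \emph{approximable} if $F$ is a pointwise limit of smooth drivers with the same $\kappa$ and $N$.

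We need two elementary lemmas, which are proved in the appendix.

\begin{lemma}[Two classical estimates]\label{Lclass}
Let $\fa$ be continuous with values in $[\lambda,1]$, and let all functions be periodic.
\begin{itemize}
\item[i)] If $w$ is continuous for $x_2\ge s$ and solves $\partial_2w=\fa\partial_1^2w$ classically for $x_2>s$, then
\[
|w(x)-w(y)|\le C_\lambda\|w(s)\|\,(y_2-s)^{-1/2}d(x,y)\qquad\text{for }s<y_2\le x_2 .
\]
\item[ii)] If $Z$ is continuous on $\R\times[s,t]$ and $\partial_2Z-\partial_1^2(\fa Z)=g\in L^1$ in distributions, then
\[
\|Z(t)\|_{L^1}\le\sup\Big\{\int_0^1Z(s)\phi:\ \|\phi\|\le1,\ \|\phi'\|\le C_\lambda(t-s)^{-1/2}\Big\}+\int_s^t\|g\|_{L^1}.
\]
\end{itemize}
\end{lemma}

\begin{lemma}[Summation over scales]\label{Lsum}
Let $\gamma\in(1,2)\cup(2,3)$. Suppose that smooth functions $D_j$, $j\ge0$, on a ball of radius at most one around $x$ satisfy
\[
|\partial^kD_j(y)|\le2^{j(|k|-\alpha)}\big(2^{-j}+d(x,y)\big)^{\gamma-\alpha}\qquad\text{for }|k|\le4 .
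\]
Then $|\sum_jD_j(y)-P(y)|\lesssim d^\gamma(x,y)$ on this ball, where $P$ is a polynomial in $y-x$ of degree less than $\gamma$ with coefficients $\lesssim1$.
\end{lemma}

\subsection{Drivers from offline products and from models}\label{sec:models}

\textit{Offline products.} Let $\alpha\in(\frac23,1)$ and let $f\in C^{\alpha-2}(\R^2)$ be periodic. For $a_0\in[\lambda,1]$ let $v(a_0)=v(\cdot,a_0)$ be the bounded solution of $(\partial_2-a_0\partial_1^2+1)v=f$. We consider the following condition.
\begin{itemize}
\item[\textbf{(A)}] There are periodic distributions $v(a_0)\diamond\partial_1^2v(a_0')$ such that, for $j,k\le2$ and all $x$,
\[
\big|\big\langle\partial_{a_0}^j\partial_{a_0'}^k\big(v(a_0)\diamond\partial_1^2v(a_0')-v(x,a_0)\partial_1^2v(a_0')\big),\varphi^r_x\big\rangle\big|\le N_0r^{2\alpha-2}.
\]
\end{itemize}
This is the commutator condition of \cite{RS}, written with test functions (see Section \ref{sec:constr}). We do not need periodicity in time. Put $\xi_x:=v\diamond\partial_1^2v-v(x)\partial_1^2v$, with $a_0'=a_0$.

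A continuous function $U$ is \emph{locally modelled} if, for a locally bounded $\nu$ and with $a_0=a(U(x))$,
\[
U(y)-U(x)-(v(y)-v(x))-\nu(x)(y-x)_1=O(d^{2\alpha}(x,y))
\]
locally uniformly. In that case $a(U)\diamond\partial_1^2U$ is the unique distribution that satisfies, locally uniformly,
\begin{equation}\label{prod}
\begin{gathered}
|\langle a(U)\diamond\partial_1^2U-\Xi_x,\varphi^r_x\rangle|\lesssim r^{3\alpha-2},\\
\Xi_x:=a(U(x))\partial_1^2U+a'(U(x))\big(\xi_x+\nu(x)(\cdot-x)_1\partial_1^2v\big)\big|_{a_0=a(U(x))}.
\end{gathered}
\end{equation}
At positive times this is the product used in \cite{RS}.

\medskip\noindent\textit{Multi-index models.} Let $\alpha\in(0,1)$ with $2/\alpha\notin\mathbb N$. We recall the part of \cite[Assumptions 1 and 2]{OSSW} that we use. The monomial $\mathsf z_x^m\prod_{k\ge1}\mathsf z_k^{n_k}$ has homogeneity $h=m+\alpha(1-m+\sum_kkn_k)$. Only monomials with $m\in\{0,1\}$ and $h<2$ are retained. A \emph{model} consists of linear combinations $\Pi_x(y)$ and $\tau_{yx}$ of these, whose coefficients are analytic in $a_0$ on a complex neighbourhood of $[\lambda,1]$. The coefficient of $\mathsf z_x$ in $\Pi_x(y)$ is $(y-x)_1$. A coefficient of homogeneity $h$ is $O(d^h(x,y))$ in $\Pi_x(y)$; in $\tau_{yx}$ it is $O(d^{h-1}(x,y))$ and vanishes unless $h>1$. Finally, on the retained monomials,
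\begin{equation}\label{reexp}
\Pi_x(z)-\Pi_x(y)=\sum_{j\ge0}\sum_{i=0,1}\frac1{j!}\Pi_x(y)^j\,\tau_{yx}^i\,(D^{(0)})^j\partial_{\mathsf z_x}^i\Pi_y(z),
\end{equation}
where $D^{(0)}=\mathsf z_1\partial_{a_0}+\sum_{k\ge1}(k+1)\mathsf z_{k+1}\partial_{\mathsf z_k}$. We take models to be periodic, with uniform bounds for $d(x,y)\le1$.

\begin{proposition}[Construction of drivers]\label{Pdriver}\
\begin{itemize}
\item[i)] Let $\alpha\in(\frac23,1)$, assume \textbf{\upshape(A)}, and let $a'''$ be bounded. There is an approximable driver with $\kappa=3\alpha$ whose solutions are exactly the periodic, locally modelled distributional solutions of the equation in \eqref{ivp}. On bounded sets of data, $N$ is bounded, and $\delta N$ is at most a multiple of $\|\delta f\|_{C^{\alpha-2}}$ plus the constant in \textbf{\upshape(A)} for the difference of the two commutators, with $j,k\le1$.
\item[ii)] Let $2/\alpha\notin\mathbb N$ and let all derivatives of $a$ be bounded. For any model, evaluating $\Pi_x(y)-\mathsf z_x(y-x)_1$ and $\tau_{yx}$ at $a_0=a(u)$, $\mathsf z_k=a^{(k)}(u)/k!$, $\mathsf z_x=\nu$ gives a driver $(F,G)$. It is approximable if the model is a pointwise limit of smooth models with uniform bounds.
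\end{itemize}
\end{proposition}

For the smooth models of \cite{OSSW}, equation \eqref{classical} is the renormalized equation of that paper with the massive term added. Our estimates depend on $N$ only, so they are uniform in the counterterm.

\subsection{Discussion and statement of our results}

\begin{theorem}[Well-posedness]\label{T1}
Let $\alpha\in(0,1)$ and consider an approximable driver with constant $N$. Let $0<\beta<\beta_*$ and $A\ge1$, and set $\gamma:=\frac12(\alpha-\beta(2-\alpha))>0$. Below, $C$ depends only on $\alpha,\kappa,a,N,\beta,A$.
\begin{itemize}
\item[i)] (Construction of the solution operator) If $\|\mu\|_{-\beta}\le A$, there is a solution $U$ on $(0,\infty)$ with
\begin{equation}\label{trace}
\limsup_{t\downarrow0}\|b(U(t))\|_{-\beta}<\infty\qquad\text{and}\qquad b(U(t))\to\mu\ \text{ in distributions as }t\downarrow0 .
\end{equation}
It satisfies $\|U(t)\|\le C(1+t^{-\beta/2})$ for all $t>0$. Every solution on an interval $(0,T)$ that satisfies \eqref{trace} agrees with $U$.
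\item[ii)] (Stability) For two such drivers and initial conditions,
\[
\|\delta U(t)\|_{L^1}\le Ce^{Ct}\Big(\delta N+\min\big\{\|\delta\mu\|_{L^1},\,t^{-1/2}\|\delta\mu\|_{-\beta}^\gamma\big\}\Big).
\]
For compact $I\subset(0,\infty)$, the $C^\alpha(\R\times I)$-norm of $\delta U$ is at most $C_I(\delta N+\min\{\|\delta\mu\|_{L^1},\|\delta\mu\|^\gamma_{-\beta}\})$.
\item[iii)] (Lebesgue data, endpoint included) Let $p_*\le p<\infty$. For every $U_{int}\in L^p$ there is exactly one solution $U\in C([0,\infty);L^p)$ with $U(0)=U_{int}$. The map $U_{int}\mapsto U$ is continuous from $L^p$ to $C([0,T];L^p)$ for every $T$.
\end{itemize}
\end{theorem}

By Proposition \ref{Pdriver}, this applies under the hypotheses of \cite[Theorem 2]{RS}, with the smallness conditions deleted. When those conditions hold, $U$ is the solution constructed there.

\begin{theorem}[Sharpness]\label{T2}
Let $\alpha\in(0,1)$ and $a(u)=(4+\cos u)^{-1}$. Let $U_{int}$ be the periodic function equal to $\operatorname{sgn}(x_1)|x_1|^{-\beta_*}$ on $[-\frac12,\frac12)$. There are an approximable driver and two different solutions $U^\pm$ on $(0,\infty)$ such that
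\[
\sup_{t>0}\|b(U^\pm(t))\|_{-\beta_*}<\infty\qquad\text{and}\qquad \lim_{t\downarrow0}\|U^\pm(t)-U_{int}\|_{L^p}=0\ \text{ for }1\le p<p_* .
\]
If $\alpha>\frac23$, the driver comes from a space-time periodic $f\in C^{\alpha-2}$ with offline products satisfying \textbf{\upshape(A)}.
\end{theorem}

Theorem \ref{T1} rests on two propositions. They involve a small number $\eps\le\frac18$, which will depend only on $\alpha,\kappa,a$.

\begin{definition}[Good intervals]
Let $U$ be continuous on $\R\times J$, where $J$ is a compact interval, and a solution on the interior of $J$. We call $J$ \emph{good} if $N|J|^{\alpha/2}\le\eps$, $|J|\sup_J\|U\|\le\eps$, and
\[
|U(x)-U(y)|\le\eps\qquad\text{whenever }x_2,y_2\in J\text{ and }d(x,y)\le|J|^{1/2}.
\]
Its \emph{cost} is $c(J):=N|J|^{\alpha/2}+|J|\sup_J\|U\|\le2\eps$. For two solutions we take the larger cost.
\end{definition}

Subintervals of good intervals are good. The first proposition removes the singular product on a good interval.

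\begin{proposition}[Reduction to a classical equation]\label{Pred}
Let $\eps$ be small and let $J$ be good for $U$. There is a continuous periodic function $U^\sharp$ on $\R\times J$, of class $C^\kappa_{loc}$ in the interior and equal to $U$ at both endpoints, such that $\|U^\sharp-U\|\lesssim N|J|^{\alpha/2}$ and
\[
H:=(\partial_2-a(U)\partial_1^2+1)U^\sharp,\qquad \tilde H:=\partial_2b(U^\sharp)-\partial_1^2U^\sharp
\]
satisfy
\begin{equation}\label{H}
\int_J\big(\|H\|+\|\partial_1U^\sharp\|\big)\lesssim N|J|^{\alpha/2},\qquad\int_J\|\tilde H\|\lesssim c(J).
\end{equation}
If $J$ is good for two solutions, whose drivers may differ, then
\begin{equation}\label{dH}
\int_J\|\delta\tilde H\|_{L^1}\lesssim c(J)\Big(\sup_J\|\delta U\|_{L^1}+\delta N\Big).
\end{equation}
The implicit constants depend only on $\alpha,\kappa,a$, and not on $\eps$ or $N$.
\end{proposition}

The second proposition produces good intervals from a bound on the supremum. The linear dependence of the inverse length scale on $M$ is what gives the sharp exponents.

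\begin{proposition}[Large solutions]\label{Pgood}
There is $c_1\in(0,1)$, depending on $\alpha,\kappa,a,N$, with the following property. Let $U$ be a solution near $[t_0,t_0+\tau]$, with $|U|\le M$ on this interval, where $M\ge1$ and $\tau^{\alpha/2}M^{1-\alpha}\le c_1$. Then every subinterval of $[t_0+\frac\tau3,t_0+\tau]$ of length at most $c_1\tau M^{-2}$ is good.
\end{proposition}

\section{Proof of Proposition \ref{Pred}: Main PDE ingredient}

In this section constants depend only on $\alpha,\kappa,a$. Fix $\psi\in C_c^\infty(B_1)$, even in $x_1$ and with integral one. Given a scale $r$, let $\psi_j:=\psi_0^{2^{-j}r/4}$ be its rescalings. For a measurable family $(F_x)_x$ of continuous functions we define the paraproduct
\[
\Lambda^r(y):=\sum_{j\ge0}\int\psi_j(y-x)\,\big(F_x*(\psi_{j+1}-\psi_j)\big)(y)\,\mathrm dx .
\]
It is linear in the family and involves only points of $B_{r/4}(y)$.

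\begin{lemma}[Paraproduct]\label{Lpara}
Suppose that $|F_x(y)|\le d^\alpha(x,y)$ for $x,y\in B_1$. Suppose also that for all $x,y\in B_1$ there is an affine function $l$ with
\[
|F_x(z)-F_y(z)-l(z)|\le d^\alpha(y,z)D^{\kappa-\alpha}\qquad\text{for }z\in B_1 .
\]
Then $|\Lambda^1|\lesssim1$ on $B_{3/4}$. For $x\in B_{1/2}$ there is a polynomial $P_x$ of degree at most two, with coefficients $\lesssim1$, such that $|\Lambda^1-F_x-P_x|\lesssim d^\kappa(x,\cdot)$ on $B_{1/4}(x)$. The maps $x\mapsto\partial_1^2P_x$ and $x\mapsto\partial_2P_x$ have $C^{\kappa-2}(B_{1/2})$-norm $\lesssim1$.
\end{lemma}

\begin{proof}
The $j$-th term of $\Lambda^1$ is $O(2^{-j\alpha})$. Moreover $\Lambda^1-F_x=-F_x*\psi_0+\sum_jD_j$, where
\[
D_j(y)=\int\psi_j(y-x')\big((F_{x'}-F_x)*(\psi_{j+1}-\psi_j)\big)(y)\,\mathrm dx' .
\]
Since $\psi_{j+1}-\psi_j$ annihilates affine functions, Lemma \ref{Lsum} applies with exponent $\kappa$. The function $F_x*\psi_0$ is smooth with bounded derivatives, so we obtain $P_x$. If $\rho=d(x,y)\le\frac18$, then on $B_\rho(y)$ the polynomial $P_x-P_y$ is within $O(\rho^\kappa)$ of $F_y-F_x$, hence of an affine function. Its coefficients of degree two are therefore $O(\rho^{\kappa-2})$.
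\end{proof}

From now on $F_x$ is the family from Definition \ref{sol}. Let $B$ be a ball of radius $r$ whose closure lies in the domain of a solution $U$. We say that $U$ is \emph{flat} on $B$ if each of $Nr^\alpha$, $r^2\sup_B|U|$ and $\operatorname{osc}_BU$ is at most $\eps$.

\begin{lemma}[Interior estimates]\label{Lloc}
Let $\eps$ be small and let $U$ be flat on $B_{32r}(x)$. Then $U^r:=U-\Lambda^r$ is of class $C^\kappa$ near $x$. With $E^r:=(\partial_2-a(U)\partial_1^2)U^r+U$ we have, at the point $x$,
\begin{equation}\label{loc}
(Nr^\alpha)^{-1}\big(|\Lambda^r|+r^2|E^r|\big)+r|\partial_1U^r|+r^2|\partial_1^2U^r|\lesssim1 .
\end{equation}
On $B_{r/8}(x)$ we have $r^\alpha[U]_\alpha+r|\nu|+r^2|\tilde\nu|\lesssim1$, and \eqref{exp} holds with a constant $\lesssim r^{-\kappa}$.

If two solutions are flat on $B_{32r}(x)$, then \eqref{loc} holds for $\delta\Lambda^r,\delta E^r,\delta U^r$ with right-hand side
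\[
\mathcal D_r(x):=\fint_{B_{2r}(x)}|\delta U|+\delta N,
\]
and $\|\delta U\|+r^\alpha[\delta U]_\alpha\lesssim\mathcal D_r(x)$ on $B_r(x)$.
\end{lemma}

\begin{proof}
Call $U$ \emph{controlled} on a ball of radius $r$ if it is flat there and
\[
r|\nu(x)|\le\tfrac18,\qquad|S(x,y)|\le r^{-2}d^2(x,y)
\]
for all $x,y$ in the ball. Both flatness and control pass to smaller balls.

\step{1}{Control improves itself} Let $U$ be controlled on a ball of radius $r$, and rescale this ball to $B_1$. Then $\nu$ and $G$ are multiplied by $r$, and the massive term becomes $r^2U$. The bound \eqref{D1} holds with $N_r:=Nr^\alpha\le\eps$. Since $r\le\frac18$ and $\kappa-\alpha>1$, the bound \eqref{D2} gives
\[
|R|+|\partial_uR|+|\partial_\nu R|\lesssim N_rd^\alpha(y,z)D^{\kappa-\alpha}\qquad\text{for }x,y,z\in B_1,\ |\nu|\le\tfrac18 .
\]
Write $G=G(x,y;U(x),\nu(x))$, $S=S(x,y)$ and $S'=\nu(y)-\nu(x)-G$, and let
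\[
\Delta=\Delta(x,y,z):=F_x(z)-F_x(y)-G\,(z-y)_1-F_y(z).
\]
For $\bu=(U(x),\nu(x))$ we have $\bu'=(U(y)-S,\nu(y)-S')$. The definitions therefore give the two identities
\begin{gather}
\Delta=R(x,y,z;\bu)-S\int_0^1\partial_uF(y,z;U(y)-\theta S,\nu(y))\,\mathrm d\theta-S'F^1(y,z;U(y)-S),\label{id1}\\
S'\,(z-y)_1=S(x,z)-S(x,y)-S(y,z)+\Delta .\label{id2}
\end{gather}
As $\kappa-\alpha\le2$, the first one yields $|\Delta|\lesssim N_rd^\alpha(y,z)(D^{\kappa-\alpha}+|S'|d(y,z))$. In the second one take $z=y\pm\frac12d(x,y)e_1\in B_1$. After absorption we get $|S'|\lesssim d(x,y)$, and then
\[
|\Delta|\lesssim N_rd^\alpha(y,z)D^{\kappa-\alpha}\qquad\text{for all }x,y,z\in B_1 .
\]
So Lemma \ref{Lpara} applies, with all bounds multiplied by $N_r$.

By that lemma and \eqref{exp}, the function $U^r$ has at every point of $B_{1/2}$ a polynomial expansion with a uniform error of order $\kappa$. By Campanato's characterization it is of class $C^\kappa$, and these expansions are its Taylor polynomials. Comparing coefficients gives
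\begin{equation}\label{eqUr}
(\partial_2-a(U)\partial_1^2)U^r=E-r^2U,\qquad E(x):=-(\partial_2-a(U(x))\partial_1^2)P_x ,
\end{equation}
where $E$ is the rescaled $r^2E^r$. Control implies $[U]_\alpha\lesssim1$, and $\kappa-2\le\alpha$. Hence $\|E\|_{\kappa-2}\lesssim N_r$ and $\|r^2U\|_{\kappa-2}\lesssim\eps$ on $B_{1/2}$. Since also $|U^r-U(0)|\lesssim\eps$, the interior Schauder estimate gives
\begin{equation}\label{small}
\|U^r-U(0)\|_{\kappa;B_{1/4}}\lesssim\eps .
\end{equation}
For $x,y\in B_{1/8}$ we have
\begin{equation}\label{back}
U(y)-F_x(y)=U^r(y)+P_x(y)+O(N_rd^\kappa(x,y)).
\end{equation}
Thus $|\nu|+|\tilde\nu|\lesssim\eps$ and $|S(x,y)|\lesssim\eps d^2(x,y)$ on $B_{1/8}$, and the constant in \eqref{exp} is $\lesssim\eps$ there.

\step{2}{Flatness implies control} Let $U$ be flat on a ball $B$. For $x\in B$ let $\rho(x)$ be the distance to $\partial B$, and put
\[
X(x):=|\nu(x)|+\sup_{y\in B\setminus\{x\}}\frac{|S(x,y)|^{1/2}}{d(x,y)},\qquad K:=\sup_B\rho X<\infty .
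\]
Suppose that $K>1$. Choose $x$ with $\rho(x)X(x)\ge K/2$ and let $r'=\rho(x)/(16K)$. On $B_{r'}(x)$ we have $X\le1/(8r')$, so $U$ is controlled there. By Step 1,
\[
r'|\nu(x)|\lesssim\eps\qquad\text{and}\qquad|S(x,y)|\lesssim\eps\,(d(x,y)/r')^2\quad\text{for }d(x,y)<r'/8 .
\]
For the other $y\in B$ the last bound holds too, because flatness and \eqref{D1} give $|S(x,y)|\lesssim\eps(1+d(x,y)/r')$. Hence $\frac1{32}\le r'X(x)\lesssim\eps^{1/2}$, which is false for small $\eps$. So $K\le1$.

For $B=B_{32r}(x)$ this shows that $U$ is controlled on $B_{2r}(x)$. Step 1 on $B_r(x)$ now gives all claims about a single solution.

\step{3}{Differences} For a ball $B$ of radius $r$ on which both solutions are controlled, let
\[
Y(B):=\delta N+\sup_B|\delta U|+r\sup_B|\delta\nu|+r^2\sup_{x\ne y\in B}\frac{|\delta S(x,y)|}{d^2(x,y)} .
\]
Rescale $B$ to $B_1$ and write $Y=Y(B)$. By \eqref{D1}, $|\delta F_x(y)|\lesssim N_rYd^\alpha(x,y)$, and so $\|\delta U\|_\alpha\lesssim Y$. We take differences in \eqref{id1}, using the derivative bounds in \eqref{D1} and \eqref{D2} together with $|S_i|\le d^2(x,y)$ and $|S_i'|\lesssim d(x,y)$. This gives
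\[
|\delta\Delta|\lesssim N_rd^\alpha(y,z)\big(YD^{\kappa-\alpha}+|\delta S'|\,d(y,z)\big).
\]
As before, \eqref{id2} implies $|\delta S'|\lesssim Yd(x,y)$. Hence Lemma \ref{Lpara} applies to $\delta F_x$ with the factor $N_rY$, and on $B_{1/2}$ we obtain
\begin{equation}\label{dLE}
\|\delta\Lambda^r\|+\|\delta E\|_{\kappa-2}\lesssim N_rY .
\end{equation}
By \eqref{eqUr},
\[
(\partial_2-a(U_1)\partial_1^2)\delta U^r=\delta E-r^2\delta U+(a(U_1)-a(U_0))\partial_1^2U_0^r .
\]
By \eqref{small} and \eqref{dLE}, the right-hand side has $C^{\kappa-2}(B_{1/4})$-norm $\lesssim\eps Y$. The interior Schauder estimate, with the $L^1$-norm as lower order term, gives
\begin{equation}\label{dU}
\|\delta U^r\|_{\kappa;B_{1/8}}\lesssim\fint_{B_1}|\delta U|+\eps Y .
\end{equation}
We insert this into the difference version of \eqref{back}. In the original variables we find, for every ball $B_\rho(z)\subset B_{2r}(x)$,
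\begin{equation}\label{Yrec}
Y(B_{\rho/8}(z))\lesssim\fint_{B_\rho(z)}|\delta U|+\delta N+\eps Y(B_\rho(z)).
\end{equation}

Let $K:=\sup\{\rho^3Y(B_\rho(y)):B_{2\rho}(y)\subset B_{2r}(x)\}<\infty$. For such balls
\[
Y(B_\rho(y))\lesssim\sup_{z\in B_\rho(y)}Y(B_{\rho/16}(z)),
\]
since at distances above $\rho/16$ the quantity $|\delta S|$ is bounded by the first three terms of $Y$. Applying \eqref{Yrec} on $B_{\rho/2}(z)$ gives $K\lesssim r^3\mathcal D_r(x)+\eps K$. Therefore $Y(B_r(x))\lesssim\mathcal D_r(x)$, and \eqref{dLE} and \eqref{dU} on $B_r(x)$ finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pred}]
Let $J=[s,t]$, $\rho^2(x_2)=(x_2-s)(t-x_2)/|J|$ and $r_k=2^{-k}|J|^{1/2}$. Take a smooth partition of unity $\eta_k(x_2)$ of $(s,t)$ with
\[
\operatorname{supp}\eta_k\subset\{64r_k\le\rho\le256r_k\},\qquad|\eta_k'|\lesssim r_k^{-2}.
\]
The support of $\eta_k$ has measure $\lesssim r_k^2$. If $x_2$ belongs to it, then $U$ is flat on $B_{32r_k}(x)$. Set
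\[
U^\sharp:=\sum_k\eta_kU^{r_k}=U-\sum_k\eta_k\Lambda^{r_k}.
\]
Since $\sum_k\eta_k'=0$,
\begin{align*}
H&=\sum_k\eta_k(E^{r_k}-\Lambda^{r_k})-\sum_k\eta_k'\Lambda^{r_k},\\
\tilde H&=b'(U^\sharp)\big(H-U^\sharp+(a(U)-a(U^\sharp))\partial_1^2U^\sharp\big).
\end{align*}
On the support of $\eta_k$, Lemma \ref{Lloc} gives
\begin{gather*}
|U^\sharp-U|\lesssim Nr_k^\alpha,\qquad|H|+|\partial_1U^\sharp|\lesssim Nr_k^{\alpha-2},\qquad|\tilde H|\lesssim Nr_k^{\alpha-2}+|U|,\\
|\delta\tilde H(x)|\lesssim\big(Nr_k^{\alpha-2}+|U_0|+|U_1|\big)\sum_{l:\,x_2\in\operatorname{supp}\eta_l}\mathcal D_{r_l}(x).
\end{gather*}
In the last line we used $|\delta(a(U)-a(U^\sharp))|\lesssim|\delta(U-U^\sharp)|+|U_0-U_0^\sharp|(|\delta U|+|\delta U^\sharp|)$. The integral of $\mathcal D_{r_l}$ over a period in $x_1$ is at most $\sup_J\|\delta U\|_{L^1}+\delta N$. Integrating in time and using $\sum_kr_k^\alpha\lesssim|J|^{\alpha/2}$ proves the proposition.
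\end{proof}

\section{Argument for Theorem \ref{T1}: Treatment of the initial layer}

We begin with a consequence of Proposition \ref{Pred}. Let $J=[s,t]$ be good for two solutions, and let $Z:=b(U_1)-b(U_0)$, so that $|\delta U|\le|Z|$. We have $\delta U^\sharp=\fa\,\delta b(U^\sharp)$ for a continuous $\fa$ with values in $[\lambda,1]$. Lemma \ref{Lclass} ii) and \eqref{dH}, applied on all $[s,t']\subset J$, give
\[
\sup_J\|Z\|_{L^1}\le\|Z(s)\|_{L^1}+C_0c(J)\Big(\sup_J\|Z\|_{L^1}+\delta N\Big).
\]
We now fix $\eps$ so small that also $4C_0\eps\le1$. Then the last term can be absorbed. If $[s,t]$ is divided into good intervals of total cost $\Sigma$, iteration yields
\begin{equation}\label{gron}
\|Z(t)\|_{L^1}+\delta N\le e^{2C_0\Sigma}\big(\|Z(s)\|_{L^1}+\delta N\big).
\end{equation}
From here on constants may also depend on $N$ and on the exponents $\beta,p$. All statements hold for any initial time, since time shifts of a driver are drivers with the same constant.

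\subsection{Proof of Proposition \ref{Pgood}: Large solutions}

\begin{proof}
We may take $t_0=0$. Let
\[
K:=\sup\Big\{\frac{\sqrt{y_2}}{d(x,y)}:\ 0\le y_2\le x_2\le\tau,\ |U(x)-U(y)|\ge\eps\Big\},
\]
with $K=0$ if there is no such pair. It suffices to show $K\le2LM$ for a large constant $L$. Indeed, the oscillation condition for good intervals then holds once $c_1$ is small. The other two conditions follow from $\tau^{\alpha/2}M^{1-\alpha}\le c_1$.

Suppose that $K>2LM$. By continuity and periodicity the supremum is attained at some pair $(x,y)$. Put $\ell=d(x,y)$ and $\rho=LM\ell<\frac12\sqrt{y_2}$. Since $\ell\le\sqrt\tau/M$, we have $M\ell^\alpha\le c_1$. By the definition of $K$, all subintervals of $[y_2-\rho^2,x_2]$ of length at most $\ell^2/4$ are good. Divide $[y_2-\rho^2,y_2]$ into $n\le8L^2M^2$ equal intervals with length between $\ell^2/8$ and $\ell^2/4$. Divide $[y_2,x_2]$ into four equal intervals, and call all the nodes $s_0,s_1,\dots$

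Let $P_{t,s}$ be the propagator of $\partial_2-a(U)\partial_1^2$, whose coefficient is H\"older continuous. By \eqref{H} and the maximum principle, $e_j:=U(s_j)-P_{s_j,s_{j-1}}U(s_{j-1})$ satisfies $\|e_j\|\lesssim\ell^\alpha+M\ell^2\lesssim\ell^\alpha$. We have
\[
U(s_k)=P_{s_k,s_0}U(s_0)+\sum_{1\le j\le k}P_{s_k,s_j}e_j .
\]
Apply Lemma \ref{Lclass} i) to the first term and to the terms with $j<n$, and bound the five remaining terms by their supremum. This gives
\[
\eps\le|U(x)-U(y)|\lesssim\frac{M\ell}{\rho}+\ell^\alpha\Big(1+\sum_{j<n}(n-j)^{-1/2}\Big)\lesssim\frac1L+LM\ell^\alpha\le\frac1L+Lc_1 .
\]
This is impossible if we choose first $L$ large and then $c_1$ small.
\end{proof}

We record two consequences. First, suppose that $|U|\le M$ on $[t/4,t]$, with $M\ge1$ and $t^{\alpha/2}M^{2-\alpha}\le c_1$. Then $[t/2,t]$ splits into $O(M^2)$ equal good intervals, and
\begin{equation}\label{dyad}
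\text{their total cost is }\lesssim t^{\alpha/2}M^{2-\alpha},\qquad\operatorname{osc}_IU(t)\lesssim1+\eta M\quad\text{if }|I|=\eta\sqrt t ,
\end{equation}
where $I$ is an interval in space. The partition depends only on $t$ and $M$.

Second, we have \emph{compactness}. Consider a locally bounded sequence of solutions whose drivers have the same constant and converge pointwise to a driver. By Proposition \ref{Pgood} and Lemma \ref{Lloc}, the quantities $[U]_\alpha$, $\nu$, $\tilde\nu$ and the constant in \eqref{exp} are locally bounded along the sequence. So a subsequence converges locally uniformly. Taking for each $x$ a limit point of $(\nu(x),\tilde\nu(x))$ shows that the limit is a solution.

\subsection{Proof of parts i) and ii): Distributional data}

\begin{proof} There are four steps.

\step{1}{A priori bound for short times} Let $U$ be a solution that is continuous up to time $0$, with $\|b(U(0))\|_{-\beta}\le A$. We claim that there are $B\lesssim A$ and $T=T(A)\le1$ such that, for $t\le T$ in the domain of $U$,
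\begin{equation}\label{apriori}
\|U(t)\|\le Bt^{-\beta/2}\qquad\text{and}\qquad\|b(U(t))\|_{-\beta}\lesssim A .
\end{equation}
The first bound holds for small $t$, because $U$ is bounded. Assume that it holds on $(0,t]$, with $B\ge1$. For small $T$ we may use \eqref{dyad} at the times $s=2^{-n}t$, with $M=2Bs^{-\beta/2}$. It divides $(0,t]$ into good intervals with
\begin{equation}\label{total}
\sum_{J\subset[s/2,s]}c(J)\lesssim B^2s^\gamma,\qquad\text{hence}\qquad\sum_Jc(J)\lesssim B^2T^\gamma\le1 .
\end{equation}
Concatenate the functions $U^\sharp$ of these intervals. The result is continuous on $[0,t]$. Fix $\bar x\in\R$ and set
\[
h(x_1,s):=\int_{\bar x}^{x_1}b(U^\sharp(\cdot,s))+\int_0^s\partial_1U^\sharp(\bar x,\cdot).
\]
Inside each good interval, $(\partial_2-a(U^\sharp)\partial_1^2)h=\int_{\bar x}^{x_1}\tilde H$.

Let $\sqrt t\le\rho\le1$ and $\Omega:=(\rho^2+2s+(x_1-\bar x)^2)^{1/2}$. Then $\partial_2\Omega\ge\partial_1^2\Omega\ge0$, and $|h|\le2A\rho^{-\beta}\Omega$ at time $0$. The maximum principle, \eqref{H} and \eqref{total} give
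\[
|h(\cdot,t)|\le\Big(2A\rho^{-\beta}+\int_0^t\|\tilde H\|\Big)\Omega(\cdot,t)\lesssim A\rho^{-\beta}\Omega(\cdot,t).
\]
Since $\bar x$ is arbitrary,
\begin{equation}\label{avg}
\Big|\int_Ib(U(t))\Big|\lesssim A\rho^{1-\beta}\qquad\text{for intervals with }|I|\le\rho .
\end{equation}
Take $\rho=\sqrt t$. Every interval of length $\eta\sqrt t$, $\eta\le1$, contains a point where $|U(t)|\lesssim\eta^{-1}At^{-\beta/2}$. By the oscillation bound in \eqref{dyad},
\[
\|U(t)\|\le C(\eta^{-1}A+\eta B)t^{-\beta/2}\le\tfrac12Bt^{-\beta/2},
\]
if $\eta=1/(4C)$ and $B=16C^2A$. By continuity the first bound in \eqref{apriori} holds up to time $T$. The second one follows from \eqref{avg} for $|I|\ge\sqrt t$, and from the first one for $|I|\le\sqrt t$.

\step{2}{Bounded data stay bounded} There is $c_2\ge1$ such that, for a smooth driver and a classical solution,
\begin{equation}\label{bdd}
\|U(s)\|\le c\ \text{ and }\ c\ge c_2\qquad\Longrightarrow\qquad\|U(t)\|\le c+1\ \text{ for all }t\ge s .
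\end{equation}
To see this, let $U^c$ be the classical solution equal to $c$ at time $s$, and let $\tau=\eps/(8c)$. If $t\le s+\tau$ and $|U^c-c|\le\eps/2$ on $[s,t]$, then $[s,t]$ is good, provided $c_2$ is large. By \eqref{H}, and after increasing $c_2$,
\[
\|U^c(t)-ce^{-(t-s)}\|\le C\tau^{\alpha/2}\le\eps/32 .
\]
In particular $|U^c(t)-c|<\eps/4$. By continuity these bounds hold up to time $s+\tau$, where $U^c\le c-\eps/16+\eps/32\le c$. The same argument applies to $-c$. By comparison, $|U|\le c+1$ on $[s,s+\tau]$ and $\|U(s+\tau)\|\le c$. Iteration gives \eqref{bdd}.

\step{3}{Existence} Let $\mu_n$ be mollifications of $\mu$ with a non-negative kernel. Let $U^n$ solve \eqref{classical} for the approximating smooth drivers, with $b(U^n(0))=\mu_n$. Steps 1 and 2 give $\|U^n(t)\|\le C(1+t^{-\beta/2})$. By compactness a subsequence converges to a solution $U$ on $(0,\infty)$, which inherits this bound and \eqref{apriori}. Testing the equation for $b((U^n)^\sharp)$ with a smooth periodic $\phi$ gives
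\[
\Big|\int_0^1(b(U^n(t))-\mu_n)\phi\Big|\le C_{A,\phi}\big(t^{1-\beta/2}+t^\gamma\big)\qquad\text{for }t\le T .
\]
So \eqref{trace} holds. If $\|\mu\|\le c$ with $c\ge c_2$, then moreover $|U|\le c+1$.

\step{4}{Stability and uniqueness} Let $U_0,U_1$ be any solutions that satisfy \eqref{trace}. Apply Step 1 from an initial time $s$ and let $s\downarrow0$. This shows that both satisfy $\|U_i(t)\|\le Bt^{-\beta/2}$ on some $(0,T]$. For the solutions from Step 3, $B$ and $T$ depend only on $A$. Divide $(0,T]$ into common good intervals as in \eqref{total}.

We use Lemma \ref{Lclass} ii) on $[s,t]$, together with \eqref{H} and \eqref{dH}, and let $s\downarrow0$. By \eqref{trace}, the primitives of $Z(s)$ converge uniformly on $[0,1]$ to that of $\delta\mu$. Integrating by parts against $\phi$, we obtain for $t\le T$
\begin{gather*}
\|Z(t)\|_{L^1}\le e(t)+C\sum_Jc(J)\min\Big\{1,\sup_J\|Z\|_{L^1}+\delta N\Big\},\\
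e(t):=\min\big\{\|\delta\mu\|_{L^1},\,Ct^{-1/2}\|\delta\mu\|_{-\beta}\big\}.
\end{gather*}
Thus $y:=\sup_{t\le T}(\|Z(t)\|_{L^1}-e(t))_+$ is finite, and by \eqref{total}
\[
y\le C\sum_{s=2^{-n}T}s^\gamma\min\{1,e(s/2)\}+CT^\gamma(y+\delta N).
\]
We decrease $T$ to absorb $y$, and use $\min\{1,e\}\le e^\gamma$. This gives
\[
y\le C\big(\delta N+\min\{\|\delta\mu\|_{L^1},\|\delta\mu\|^\gamma_{-\beta}\}\big).
\]

For equal data we get $U_0=U_1$ on $(0,T]$. By continuity every compact interval of positive times splits into good intervals, so \eqref{gron} propagates the equality. This proves uniqueness.

For $t\ge T$ the solutions from Step 3 are uniformly bounded. By Proposition \ref{Pgood}, the interval $[T,t]$ then has total cost at most $C(1+t)$. Now \eqref{gron} gives the $L^1$-estimate in ii), and Lemma \ref{Lloc} turns it into the $C^\alpha$-estimate.
\end{proof}

\subsection{Proof of part iii): The endpoint}

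At $p=p_*$ the total cost may diverge logarithmically. We make the coefficient of the logarithm small and compensate the resulting loss by truncating the datum. In this subsection $\beta=\beta_*$, so that $t^{\alpha/2}M^{2-\alpha}=(t^{\beta/2}M)^{2-\alpha}$. Let $\theta:=(p_*-1)/2>0$. Since $b$ is bi-Lipschitz, we may work with $\zeta=b(U_{int})$.

\begin{proof} Parts i) and ii) apply to bounded data, with any exponent below $\beta_*$.

\step{1}{Bounded data are attained in $L^1$} For smooth $\zeta$ we may take $\mu_n=\zeta$ in the existence proof. The maximum principle for $(U^n)^\sharp-U_{int}$, with \eqref{H} and \eqref{total}, shows that $U^n(t)\to U_{int}$ as $t\downarrow0$, uniformly in $x_1$ and $n$. So $U(t)\to U_{int}$ uniformly. By ii) and mollification, $b(U(t))\to\zeta$ in $L^1$ for every bounded $\zeta$.

\step{2}{A uniform bound for truncations} Let $\zeta$ range over a compact set $\mathcal K\subset L^{p_*}$. For $2^k\ge c_2$, let $\zeta^k$ be its truncation at the levels $\pm2^k$. Let $U^k$ be the corresponding solution and $Z^k=b(U^k)$, so that $|U^k|\le2^{k+1}$. The numbers $m_k:=\|\zeta^{k+1}-\zeta^k\|_{L^1}\le2^k|\{|\zeta|>2^k\}|$ satisfy
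\begin{equation}\label{mk}
\sum_{k\ge j}2^{k(p-1)}m_k\lesssim\int_{\{|\zeta|>2^j\}}|\zeta|^p\qquad\text{for }p\ge p_* .
\end{equation}
We claim that, for a small constant $B$ and some $T=T(\mathcal K)\le1$,
\begin{equation}\label{crit}
\|U^k(t)\|\le Bt^{-\beta/2}\qquad\text{for all }k\text{ and }t\le T .
\end{equation}
Fix $n$ and assume that this holds on $(0,t]$ for all $k\le n$, as it does for small $t$. For $k<n$ we use \eqref{dyad} for $U^k$ and $U^{k+1}$ at the dyadic times $s\le t$, with $M=\min\{2^{k+2},2Bs^{-\beta/2}\}$. This is allowed if $B$, and then $T$, are small. The total cost of $(0,t]$ is
\[
\lesssim\sum_s\min\{2^ks^{\beta/2},B\}\lesssim B\log\big(2+2^kt^{\beta/2}/B\big).
\]
For small $B$, \eqref{gron} and Step 1 therefore give
\begin{equation}\label{tele}
\|Z^{k+1}(t)-Z^k(t)\|_{L^1}\le\big(2+2^kt^{\beta/2}/B\big)^\theta m_k .
\end{equation}
If $2^j\le Bt^{-\beta/2}$ and $j\le l\le n$, summation and \eqref{mk} yield
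\begin{equation}\label{tail}
\|Z^l(t)-Z^j(t)\|_{L^1}\lesssim\sum_{k\ge j}2^{\theta(k-j)}m_k\lesssim2^{j(1-p_*)}\int_{\{|\zeta|>2^j\}}|\zeta|^{p_*}.
\end{equation}

Let $\eta\le1$ be small, and choose $j$ with $2^j\le\eta Bt^{-\beta/2}<2^{j+1}$. Then $2^{-jp_*}\lesssim(\eta B)^{-p_*}\sqrt t$. As $T\downarrow0$ we have $j\to\infty$, so the last integral in \eqref{tail} tends to zero, uniformly on $\mathcal K$. For small $T$ the left-hand side of \eqref{tail} is thus at most $2^j\eta\sqrt t$. Hence every interval of length $\eta\sqrt t$ contains a point where $|U^l(t)|\lesssim2^j$. For $l<j$ this is obvious. The oscillation bound in \eqref{dyad} now gives
\[
\|U^l(t)\|\le C(1+\eta Bt^{-\beta/2})\le\tfrac12Bt^{-\beta/2}\qquad\text{for all }l\le n,
\]
if $\eta$, and then $T$, are small. By continuity \eqref{crit} follows. So \eqref{tele} and \eqref{tail} hold for all $n$ and all $t\le T$.

\step{3}{Existence and continuity} Since $m_k\le C_{\mathcal K}2^{-2\theta k}$, the bound \eqref{tele} implies
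\begin{equation}\label{cauchy}
\sup_{t\le T}\|Z^l(t)-Z^j(t)\|_{L^1}\le C_{\mathcal K}2^{-\theta j}\qquad\text{for }l\ge j .
\end{equation}
After time $T$, each $U^k$ is the solution with the datum $Z^k(T)$, and these data are uniformly bounded. By \eqref{crit}, ii) and compactness, $U^k$ converges to a solution $U$ on $(0,\infty)$. By \eqref{cauchy}, $Z=b(U)$ lies in $C([0,T];L^1)$, satisfies $Z(0)=\zeta$, and depends continuously on $\zeta\in\mathcal K$ in that space.

To pass to $L^p$, recall that $|Z^j|\le2^{j+1}/\lambda$. Hence \eqref{tail} gives
\[
2^j\big|\{|Z(t)|>2^{j+2}/\lambda\}\big|\lesssim\sum_{k\ge j}2^{\theta(k-j)}m_k .
\]
This also holds if $2^j>Bt^{-\beta/2}$, because the set is then empty. Multiply by $2^{j(p-1)}$ and sum over $j\ge j_0$. As $\theta<p-1$, \eqref{mk} yields
\[
\int_{\{|Z(t)|>2^{j_0+2}/\lambda\}}|Z(t)|^p\lesssim\int_{\{|\zeta|>2^{j_0}\}}|\zeta|^p .
\]
So $|Z(t)|^p$ is uniformly integrable for $t\le T$ and $\zeta$ in a compact subset of $L^p$. Continuity in $t$ and in $\zeta$ therefore holds in $L^p$. For later times it follows from ii) and boundedness.

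\step{4}{Uniqueness} Let $U_0,U_1\in C([0,\infty);L^{p_*})$ be solutions with the same initial value. The set $\mathcal K=\{b(U_i(s)):s\le1,\ i=0,1\}$ is compact. For $s\in(0,1]$, part i) identifies $U_i$ after time $s$ with the solution started from the bounded datum $b(U_i(s))$. We compare it, by \eqref{cauchy}, with the solution started from the truncation at level $2^j$. We compare the two truncated solutions by ii). For $s\le t\le T$ this gives
\[
\|\delta U(t)\|_{L^1}\le2C_{\mathcal K}2^{-\theta j}+C_j\|\delta U(s)\|_{L^1}.
\]
Let $s\downarrow0$ and then $j\to\infty$. Thus $U_0=U_1$ up to time $T$, and \eqref{gron} extends this to all times.
\end{proof}

\section{Proof of Theorem \ref{T2}: Non-uniqueness at the threshold}

In Steps 1 to 5 below we write $(x,t)$ for $(x_1,x_2)$ and use subscripts for derivatives. We set
\[
\beta=\beta_*,\qquad\ell=t^{(1+\beta)/2},\qquad\text{so that}\qquad\ell^{\alpha-2}=t^{-1}\quad\text{and}\quad\ell=o(\sqrt t).
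\]
Here $b(u)=4u+\sin u$. Let $\mathcal N[u]:=b'(u)(u_t+u)-u_{xx}$, which is $b'(u)$ times the left-hand side of \eqref{classical}. We will use the local maximum principle of Krylov and Safonov \cite[Chapter VII]{Li} in the following form. If $u_t-\fa u_{xx}+u=g$ on $[t/2,t]$, with $t\le1$ and $\fa\in[\lambda,1]$, then
\begin{equation}\label{lmp}
\|u(t)\|\lesssim\sup_{s\in[t/2,t]}\Big(\sup_{|I|=\sqrt t}\fint_I|u(s)|+t\|g(s)\|\Big).
\end{equation}

\begin{proof} We construct a subsolution that lies above a supersolution at $x=0$, although both have the initial value $U_{int}$.

\step{1}{The unforced solution} We claim that there is a smooth periodic solution $\bar U$ of $\mathcal N[\bar U]=0$ for $t>0$ such that $\bar U(t)\to U_{int}$ in $L^1$ and, for $t\le1$,
\begin{equation}\label{bg1}
\int_E|\bar U(t)|\lesssim|E|^{1-\beta}\ \text{ for measurable }E\subset[0,1],\qquad\|\bar U(t)\|\lesssim t^{-\beta/2}.
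\end{equation}
Moreover, there is $c_0>0$ such that, for small $t$ and $|x|\le2c_0\sqrt t$,
\begin{equation}\label{bg2}
k:=\ell\bar U_x\sim1,\qquad|\bar U_t|+|\bar U_{xx}|\lesssim\ell^{-1}t^{-1/2}.
\end{equation}

Approximate $U_{int}$ in $L^1$ by smooth data of smaller modulus. For the classical solutions $u$, the integral $\int_0^1(|b(u)|-c)_+$ is non-increasing in time for each $c>0$. It is therefore $\lesssim c^{1-p_*}$. The choice $c=|E|^{-\beta}$ gives the first bound in \eqref{bg1}, and \eqref{lmp} gives the second. By interior estimates a subsequence converges to a smooth solution $\bar U$. By Lemma \ref{Lclass} ii), the $L^1$-distance between $b(u)$ for two approximations grows by at most $Ct$. Hence $\bar U(t)\to U_{int}$ in $L^1$.

For \eqref{bg2} let $u^\rho(x,t)=\rho^\beta\bar U(\rho x,\rho^2t)$ and $b_\rho(u)=\rho^\beta b(\rho^{-\beta}u)=4u+O(\rho^\beta)$. Then
\[
\partial_tb_\rho(u^\rho)=u^\rho_{xx}-\rho^2b_\rho'(u^\rho)u^\rho,\qquad3\le b_\rho'\le5,\qquad|u^\rho|\lesssim t^{-\beta/2}.
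\]
All the following bounds are local in $\{t>0\}$ and uniform in small $\rho$. By Lemma \ref{Lclass} i), $q=u_x^\rho$ is bounded. It solves $q_t=(q_x/b_\rho'(u^\rho))_x-\rho^2q$. So $q$ is bounded in a H\"older space by De Giorgi--Nash--Moser, and $u^\rho_{xx},u^\rho_t$ are bounded in $L^2$ by Caccioppoli's inequality.

Passing to the limit in the weak formulation shows that $u^\rho$ converges as $\rho\downarrow0$ to the solution of $4u_t=u_{xx}$ on $\R$ with datum $\operatorname{sgn}(x)|x|^{-\beta}$. The convergence of $u^\rho$ and $u^\rho_x$ is locally uniform. The limit is odd and has $u_x(0,1)>0$. So $u^\rho_x\sim1$ on a fixed neighbourhood of $(0,1)$.

There we invert $z=b_\rho(u^\rho(x,t))$ as $x=X(z,t)$. With $\phi=b_\rho^{-1}$, the equation becomes $X_t=-(\phi'/X_z)_z+\rho^2(\phi/\phi')X_z$. Since $\phi=\phi(z)$ does not depend on $t$, the function $Y=X_t=-u^\rho_t/u_x^\rho$ solves
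\[
Y_t=\big(\phi'X_z^{-2}Y_z\big)_z+\rho^2(\phi/\phi')Y_z .
\]
This equation is uniformly parabolic with bounded coefficients, and $Y$ is bounded in $L^2$. By Moser's estimate $Y$ is bounded near $(0,1)$. Hence so are $u^\rho_t$ and $u^\rho_{xx}$. Scaling back with $\rho=\sqrt t$ gives \eqref{bg2}.

\step{2}{Two translates} For $|x|\le\frac12$ and small $t$, let $\xi=x/(c_0\sqrt t)$. Let $\varphi(\xi)=\exp(-1/(1-\xi^2))$ for $|\xi|<1$, and $\varphi=0$ otherwise. Define
\[
\sigma:=\eta\,\ell\,\varphi(\xi),\qquad\theta^\pm(x,t):=\bar U(x\pm\sigma,t).
\]
By \eqref{bg2} we can fix $\eta>0$ so small that $\pm\sin(\theta^\pm-\bar U)\sim\pm(\theta^\pm-\bar U)\sim\varphi$. For $|\xi|\le1$ we also have $\ell\theta^\pm_x=k+o(1)$ and $|\theta_t^\pm|+|\theta^\pm_{xx}|\lesssim\ell^{-1}t^{-1/2}$.

With the derivatives of $\bar U$ taken at $(x\pm\sigma,t)$, we compute
\[
\pm\mathcal N[\theta^\pm]=\bar U_x\big(b'(\theta^\pm)\sigma_t-\sigma_{xx}\big)-\bar U_{xx}(2\sigma_x\pm\sigma_x^2)\le\frac{\eta\,\ell\,\bar U_x}{c_0^2\,t}\big(C(\varphi+|\varphi'|)-\varphi''\big).
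\]
There is $\xi_0<1$ such that the last bracket is negative for $\xi_0\le|\xi|<1$. Fix $\xi_1\in(\xi_0,1)$. Let $\chi(\xi)\in[0,1]$ be smooth, equal to one for $|\xi|\le\xi_0$, and compactly supported in $|\xi|<\xi_1$. For a large constant $L$, some $c>0$ and all small $t$, we then have
\begin{equation}\label{barrier}
\pm\Big(\mathcal N[\theta^\pm]-\frac{L\chi k^2}{2t}\sin(\theta^\pm-\bar U)\Big)\le-\frac ct\,\mathbf 1_{\{|\xi|\le\xi_1\}}.
\end{equation}
From now on we multiply $\chi$ by a smooth cut-off in $t$ that equals one near $t=0$ and has small support. Expressions containing $\chi$ are extended by zero to $[-\frac12,\frac12)^2$, and then periodically in space and time.

\step{3}{The forcing for $\alpha>\frac23$} Let
\[
V:=L\ell^\alpha\chi\sin\bar U,\qquad f:=V_{xx}=-\frac{L\chi k^2}{t}\sin\bar U+o(t^{-1}).
\]
All error terms in this step are supported in $|\xi|\le\xi_1$. We have $|V|\lesssim\ell^\alpha$, $|V_x|\lesssim\ell^{\alpha-1}$ and $|V_t|\lesssim\ell^{\alpha-2}$. Hence $V\in C^\alpha$ and $f\in C^{\alpha-2}$. Both are smooth away from $\mathbb Z^2$.

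Let $\hat\chi$ be a cut-off of the same kind as $\chi$, whose profile equals one near the support of the profile of $\chi$. With $v=v(a_0)$ and $v'=v(a_0')$, define
\[
v\diamond\partial_x^2v':=(vv'_x)_x-(1-\hat\chi)v_xv'_x .
\]
Since $2\alpha>1$, the product $vv_x'$ is a Young product, and $((v-v(z))v'_x)_x$ obeys the bound in \textbf{(A)} at every base point $z$. Where $\hat\chi\ne1$ near the origin, $f$ vanishes on a ball whose radius is comparable to the distance from the origin. Interior estimates thus give $|(1-\hat\chi)v_xv'_x|\lesssim d(\cdot,\mathbb Z^2)^{2\alpha-2}$. The averages of this function over balls of radius $r$ are $\lesssim r^{2\alpha-2}$. The same arguments apply to all parameter derivatives. So \textbf{(A)} holds.

For smooth $U$ and small $t>0$, the product \eqref{prod} is the diagonal value of $\Xi$. Hence \eqref{ivp} reads
\begin{equation}\label{eqH}
U_t-a(U)U_{xx}+U=\mathcal H,\qquad\text{with }\mathcal H=f+\hat\chi\,a'(U)\,v_x^2\big|_{a_0=a(U)} .
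\end{equation}
The interior estimate at scale $\ell$ gives $|v_x|\lesssim\ell^{\alpha-1}$ for $|\xi|\le1$. So $\mathcal H=f+o(t^{-1})$. Writing $\theta$ for $\theta^\pm$, we find
\[
b'(\theta)f=\frac{L\chi k^2}{t}\Big(\tfrac12\sin(\theta-\bar U)-4\sin\bar U-\tfrac12\sin(\theta+\bar U)\Big)+o(t^{-1}).
\]
The first term is the resonance. The other two oscillate. Up to $o(t^{-1})$ their sum equals $-K_{xx}$, where
\[
K:=-L\ell^\alpha\chi\Big(4\sin\bar U+\tfrac18\sin(\theta+\bar U)\Big).
\]
Let $\Theta^\pm:=\theta^\pm+K$. Then
\[
\mathcal N[\Theta^\pm]=\mathcal N[\theta^\pm]-K_{xx}+O(\ell^{\alpha-1}t^{-1/2}),\qquad b'(\Theta^\pm)f=b'(\theta^\pm)f+O(\ell^\alpha t^{-1}),
\]
and both errors are $o(t^{-1})$. By \eqref{barrier}, $\Theta^+$ is a subsolution and $\Theta^-$ is a supersolution of \eqref{eqH} for small $t$.

\step{4}{A driver for general $\alpha$} Let $W(x,t,u):=-L\ell^\alpha\chi\sin(u-\bar U)$. Like $V$, this function and all its $u$-derivatives are of class $C^\alpha$ in space-time, uniformly in $u$. We choose the time cut-off so that $|W_u|\le\frac12$.

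In this paragraph $x,y,z$ are again space-time points. Let $\Psi_x(u)=u+W(x,u)$ and $\Psi_{yx}=\Psi_y\circ\Psi_x^{-1}$. Then $\Psi_{yx}-\mathrm{id}$ and its derivatives are $O(d^\alpha(x,y))$. Set
\[
F^0=\Psi_{yx}(u)-u,\qquad F^1=(\Psi_{yx}'(u)-1)(y-x)_1,\qquad G=\nu(\Psi'_{yx}(u)-1).
\]
With $w=\Psi_{yx}(u)$ and $e=\nu'(y-x)_1$, the identity $\Psi_{zx}=\Psi_{zy}\circ\Psi_{yx}$ gives
\[
-R=\big[\Psi_{zy}(w+e)-\Psi_{zy}(w)-\Psi_{zy}'(w)e\big]+\big[\Psi'_{zy}(w+e)-\Psi'_{zy}(w)\big]\nu'(z-y)_1 .
\]
So \eqref{D1} and \eqref{D2} hold with $\kappa=2+\alpha$. Mollifying $W$ in space-time shows that this driver is approximable.

For small $t>0$ the driver is locally smooth, and the right-hand side of \eqref{classical} is
\[
\mathcal H=W_t-a(U)\Big(W_{xx}+\frac{2(U_x-W_x)W_{xu}}{1+W_u}\Big),
\]
with $W$ evaluated at $u=\Psi^{-1}(U)=U+O(\ell^\alpha)$. If $|U_x|\lesssim\ell^{-1}$, then
\[
b'(U)\mathcal H=\frac{L\chi k}{t}(2\ell U_x-k)\sin(U-\bar U)+o(t^{-1}).
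\]
Recall that $\ell\theta_x^\pm=k+o(1)$ and $\pm\sin(\theta^\pm-\bar U)\ge0$. By \eqref{barrier}, the functions $\Theta^\pm:=\theta^\pm$ are a subsolution and a supersolution for small $t$. This remains true if we truncate the argument $U_x$ of $\mathcal H$ at the levels $\pm\ell^{-1}t^{-\beta/4}$, which we do until the end of the next step.

\step{5}{Two solutions} In both cases $\mathcal H$ is supported in $|\xi|\le1$ and is $O(t^{-1-\beta/4})$. Locally in $t>0$ it is Lipschitz in all its arguments. Fix a small $T$. For $s<T$, let $U^{\pm,s}$ be the classical solution on $[s,T]$ that equals $\Theta^\pm(s)$ at time $s$. By comparison, $U^{+,s}\ge\Theta^+$ and $U^{-,s}\le\Theta^-$.

We have $\|\Theta^\pm(s)-\bar U(s)\|_{L^1}\lesssim\sqrt s$ and $\|\mathcal H(t)\|_{L^1}\lesssim t^{-1/2-\beta/4}$. Lemma \ref{Lclass} ii), with Gronwall's inequality for the massive term, gives the first of the bounds
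\[
\|U^{\pm,s}(t)-\bar U(t)\|_{L^1}\lesssim t^{1/2-\beta/4},\qquad\|U^{\pm,s}(t)\|\lesssim t^{-\beta/2}\quad\text{for }t\ge2s .
\]
The second follows from the first, \eqref{bg1} and \eqref{lmp}. By interior estimates, along a sequence $s\downarrow0$ we obtain classical solutions $U^\pm$ on $(0,T)$ with the same bounds. They are different, since
\[
\liminf_{t\downarrow0}\,(U^+-U^-)(0,t)\ge\liminf_{t\downarrow0}\,(\Theta^+-\Theta^-)(0,t)>0 .
\]
Lemma \ref{Lclass} i) and Duhamel's formula on $[t/2,t]$ give $|U^\pm_x|\lesssim\ell^{-1}+t^{-1/2-\beta/4}\lesssim\ell^{-1}$. So the truncation from Step 4 is inactive after we decrease $T$. Thus $U^\pm$ are solutions in the sense of Definition \ref{sol}; in the case of Step 3 we use Proposition \ref{Pdriver}. Theorem \ref{T1} extends them from time $T/2$ to bounded solutions for all later times. Finally,
\[
\|U^\pm(t)-\bar U(t)\|_{L^{p_*}}^{p_*}\lesssim t^{1/2-\beta/4}\,t^{-\beta(p_*-1)/2}=t^{\beta/4}.
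\]
Together with \eqref{bg1} and H\"older's inequality, this bounds $b(U^\pm(t))$ in $C^{-\beta}$. By \eqref{bg1}, $\bar U(t)$ is bounded in weak $L^{p_*}$. So its $L^1$-convergence to $U_{int}$ improves to $L^p$ for all $p<p_*$, and the same then holds for $U^\pm$.
\end{proof}

\section{Proof of Proposition \ref{Pdriver}: Construction of drivers}\label{sec:constr}

In the verifications of \eqref{D2} we assume $\ms\le1$. There the symbol $O(\cdot)$ includes the same bound after applying $\partial_u$ or $(1+|\nu|)\partial_\nu$.

\subsection{Offline products}

We first relate \textbf{(A)} to \cite{RS}. There the commutator bound reads $|(\xi_x)_T(x)|\lesssim T^{(2\alpha-2)/4}$, where $(\cdot)_T$ is the semigroup of $\partial_1^4-\partial_2^2$. It implies
\[
|(\xi_x)_T(y)|\lesssim T^{(\alpha-2)/4}\big(T^{1/4}+d(x,y)\big)^\alpha .
\]
For $\phi=\varphi_x^r$, the semigroup property gives
\[
\langle\xi_x,\phi\rangle=\langle(\xi_x)_{r^4},\phi\rangle+\sum_{T=2^{-n}r^4,\ n\ge1}\langle(\xi_x)_T,\phi-\phi_T\rangle .
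\]
The function $\phi-\phi_T$ is concentrated at scale $r$ around $x$ and has $L^1$-norm $O(Tr^{-4})$. So the sum is $O(r^{2\alpha-2})$. The same holds for $a_0\ne a_0'$, for parameter derivatives and for differences. Thus the condition of \cite{RS} implies \textbf{(A)}. The converse follows by cutting the Schwartz kernel of the semigroup into compactly supported pieces.

\begin{proof}[Proof of part i)] There are four steps.

\step{1}{Definition of the driver} Let $\mathcal L=\partial_2-a_0\partial_1^2+1$ and $\dot v=\partial_{a_0}v=\mathcal L^{-1}\partial_1^2v$. Put
\[
W_x:=\mathcal L^{-1}(v\diamond\partial_1^2v)-v(x)\dot v,\qquad q:=\mathcal L^{-1}(2a_0\partial_1\dot v)\in C^{1+\alpha},\qquad Q_x:=(\cdot-x)_1\dot v+q .
\]
Then $\mathcal LW_x=\xi_x$ and $\mathcal LQ_x=(\cdot-x)_1\partial_1^2v$. By \textbf{(A)}, $|\langle\xi_x,\varphi^r_y\rangle|\lesssim r^{\alpha-2}(r+d(x,y))^\alpha$. Decompose the kernel of $\mathcal L^{-1}$ into dyadic pieces and a Schwartz function, and apply Lemma \ref{Lsum} with exponent $2\alpha$. We obtain a bounded function $\omega_1$ such that, with $\omega_2:=\dot v+\partial_1q$,
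\begin{align*}
\Pi^0_x(y)&:=v(y)-v(x)&&\text{is of size }d^\alpha(x,y),\\
\Pi^1_x(y)&:=W_x(y)-W_x(x)-\omega_1(x)(y-x)_1&&\text{is of size }d^{2\alpha}(x,y),\\
\Pi^2_x(y)&:=Q_x(y)-Q_x(x)-\omega_2(x)(y-x)_1&&\text{is of size }d^{1+\alpha}(x,y).
\end{align*}
These bounds also hold for two $a_0$-derivatives of $\Pi^1$, and for all $a_0$-derivatives of $\Pi^0,\Pi^2$. Directly from the definitions,
\begin{align*}
\Pi^1_x(z)-\Pi^1_x(y)&=\Pi^1_y(z)+\Pi^0_x(y)\,\partial_{a_0}\Pi^0_y(z)+(\omega_1(y)-\omega_1(x))(z-y)_1,\\
\Pi^2_x(z)-\Pi^2_x(y)&=\Pi^2_y(z)+(y-x)_1\,\partial_{a_0}\Pi^0_y(z)+(\omega_2(y)-\omega_2(x))(z-y)_1 .
\end{align*}
The choice $z=y+d(x,y)e_1$ shows that $\omega_1\in C^{2\alpha-1}$. With $a_0=a(u)$ and $T_x:=v+a'(u)(W_x+\nu Q_x)$, we define
\begin{align*}
F(x,y;\bu)&:=\Pi_x^0(y)+a'(u)\big(\Pi^1_x(y)+\nu\Pi^2_x(y)\big)+T_x(x;\bu)(y-x)_2,\\
G(x,y;\bu)&:=a'(u)\big(\omega_1(y)-\omega_1(x)+\nu(\omega_2(y)-\omega_2(x))\big).
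\end{align*}
The bound \eqref{D1} is immediate.

\step{2}{The three-point bound} Let $\pi_0(u)=\Pi^0_y(z;a(u))$ and $\pi_i(u)=a'(u)\Pi^i_y(z;a(u))$ for $i=1,2$. The identities above give
\begin{align*}
-R={}&\big[\pi_0(u')-\pi_0(u)-(u'-u)\pi_0'(u)\big]+\big[u'-u-\Pi_x^0(y)-\nu(y-x)_1\big]\pi_0'(u)\\
&+\big[\pi_1(u')-\pi_1(u)\big]+\big[\nu'\pi_2(u')-\nu\pi_2(u)\big]+\big[T_y(y;\bu')-T_x(x;\bu)\big](z-y)_2 .
\end{align*}
We have
\begin{gather*}
u'-u=O(\ms^\alpha),\qquad u'-u-\Pi^0_x(y)-\nu(y-x)_1=O(\ms^{2\alpha}),\\
DG=O(\ms^{2\alpha}),\qquad D\big(T_y(y;\bu')-T_x(x;\bu)\big)=O(\ms^{2\alpha}).
\end{gather*}
By Taylor's formula each of the five terms is $O(d^\alpha(y,z)\ms^{2\alpha})$. This is \eqref{D2} with $\kappa=3\alpha$. It uses three derivatives of $\pi_0$ and two of $\pi_1,\pi_2$.

Now take the difference of this formula for two sets of data. Only two derivatives of $\delta\pi_0$ and one derivative of $\delta\pi_1,\delta\pi_2$ appear. The $\Pi^i$ and $\omega_i$ are linear in $(f,\xi_x)$. This gives the stated bound for $\delta N$.

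\step{3}{Approximation} Mollify $f$ and $v\diamond\partial_1^2v$ at scale $\rho$. The new $\xi_x$ is the mollification of the old one plus $(v(x)-v^\rho(x))\partial_1^2v^\rho$, where $v^\rho$ is the mollified $v$. Tested with $\varphi_x^r$, it is $\lesssim\max\{r,\rho\}^{2\alpha-2}$, and so are its parameter derivatives. We thus obtain smooth drivers with a uniform constant. They converge pointwise as $\rho\downarrow0$. For $\omega_1$ this holds because its $j$-th dyadic piece converges and is $\lesssim2^{-j(2\alpha-1)}$; the other ingredients converge uniformly.

\step{4}{The two notions of solution agree} Being locally modelled means $|S(x,y)|\lesssim d^{2\alpha}(x,y)$. Every solution in the sense of Definition \ref{sol} has this property, so let us assume it. All bounds in this step are local. As in the proof of Lemma \ref{Lloc}, the identities \eqref{id1} and \eqref{id2} give $|S'|\lesssim d^{2\alpha-1}(x,y)$ and $|\Delta|\lesssim d^\alpha(y,z)D^{2\alpha}$ for small $D$.

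Let $\mathcal L_x=\partial_2-a(U(x))\partial_1^2$. By construction $\mathcal L_xF_x=\mathcal LT_x-T_x+T_x(x)$. Hence
\begin{equation}\label{gx}
g_x:=\mathcal L_x(U-F_x)+U(x)=\partial_2U+U-f-\Xi_x+\big(\text{a function of size }d^\alpha(x,\cdot)\big).
\end{equation}
Moreover,
\[
g_x-g_y=\big(a(U(y))-a(U(x))\big)\partial_1^2S(y,\cdot)-\mathcal L_x\Delta(x,y,\cdot)+U(x)-U(y),
\]
and therefore
\begin{equation}\label{coh}
|\langle g_x-g_y,\varphi^r_y\rangle|+|\langle\Xi_x-\Xi_y,\varphi^r_y\rangle|\lesssim r^{\alpha-2}(r+d(x,y))^{2\alpha}.
\end{equation}
The reconstruction theorem (\cite[Theorem 3.10]{H}, in the formulation for germs of \cite{CZ}) states that \eqref{coh}, with $3\alpha>2$, yields a unique distribution satisfying \eqref{prod}.

The two reconstruction lemmas of \cite[Section 2.4]{RS} characterize the product used there by $(a(U)\diamond\partial_1^2U-\Xi_x)_T(x)\to0$ at positive times. Indeed, the initial layer of \cite{RS} is smooth at such times and only contributes to $\nu$. After localization this property follows from \eqref{prod}, so the two products agree.

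By \eqref{gx}, the equation in \eqref{ivp} is equivalent to
\begin{equation}\label{gsmall}
|\langle g_x,\varphi_x^r\rangle|\lesssim r^{3\alpha-2}.
\end{equation}
Applying $\mathcal L_x$ to \eqref{exp} gives \eqref{gsmall}. Conversely, \eqref{gsmall} and \eqref{coh} give $|\langle g_x,\varphi_y^r\rangle|\lesssim r^{\alpha-2}(r+d(x,y))^{2\alpha}$. Cut $g_x$ off outside a fixed neighbourhood of $x$ and convolve it with the heat kernel of $\mathcal L_x$. By Lemma \ref{Lsum}, the result has a polynomial expansion at $x$ with an error of order $3\alpha$. Near $x$ it differs from $U-F_x+U(x)(\cdot-x)_2$ by a bounded caloric function. So $S(x,\cdot)$ equals a polynomial $P$ of degree at most two, up to an error of size $d^{3\alpha}(x,\cdot)$. The affine part of $P$ vanishes because $2\alpha>1$. Letting $r\downarrow0$ in \eqref{gsmall} gives $\mathcal L_xP=-U(x)$. This is \eqref{exp}.
\end{proof}

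\subsection{Multi-index models}

\begin{proof}[Proof of part ii)]
No number $k\alpha+m$ with integers $k\ge1$, $m\ge0$ equals $1$ or $2$. Let $\kappa\le2+\alpha$ be the smallest such number above $2$. Let $\Phi_h(x,y;\bu)$ and $G_h(x,y;\bu)$ be the evaluations of the parts of $\Pi_x(y)$ and $\tau_{yx}$ of homogeneity $h$. Then $\Phi_1=\nu(y-x)_1$, $F=\sum_{h\ne1}\Phi_h$ and $G=\sum_hG_h$. The bound \eqref{D1} is clear, and
\[
R=\sum_h\big(\Phi_h(x,z;\bu)-\Phi_h(x,y;\bu)\big)-\sum_{h_0}\Phi_{h_0}(y,z;\bu').
\]
Expand the last sum around $\bu$, exactly in $\nu$ and to an order above $2/\alpha$ in $u$. This produces terms
\[
\frac1{j!}\,\Phi_{h_1}(x,y)\cdots\Phi_{h_j}(x,y)\,G_{h'}(x,y)^i\,\partial_u^j\partial_\nu^i\Phi_{h_0}(y,z),\qquad i\in\{0,1\},
\]
of weight $h=h_0+h_1+\dots+h_j+i(h'-1)$, and integral remainders of the same form with weight above $2$.

Evaluation is multiplicative, and it turns $D^{(0)}$ into $\partial_u$ and $\partial_{\mathsf z_x}$ into $\partial_\nu$. The weight $h$ is the homogeneity of the corresponding term in \eqref{reexp}. So by \eqref{reexp} the terms with $h<2$ cancel the first sum in $R$. All remaining terms have $h_0\ne1$ and $h\ge\kappa$. For them we use
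\begin{gather*}
\Phi_{h_l}(x,y)=O(\ms^{h_l}),\qquad DG_{h'}=O(\ms^{h'}),\\
\partial_u^j\partial_\nu^i\Phi_{h_0}(y,z)=O\big(d^\alpha(y,z)D^i\ms^{h_0-i-\alpha}\big).
\end{gather*}
Each of them is thus $O(d^\alpha(y,z)\ms^{h-\alpha})$, which proves \eqref{D2}. The constant depends only on $a$ and the bounds of the model. This also gives the claim on approximability.
\end{proof}

\appendix

\section{Proofs of Lemmas \ref{Lclass} and \ref{Lsum}: Classical tools}

\begin{proof}[Proof of Lemma \ref{Lclass}]
$i)$ On $\{x_1>y_1,\ t>s\}$, the bounded function $w(x_1,t)-w(y_1,t)$ is annihilated by the operator $\partial_t-\fa(x_1,t)\partial_{x_1}^2-\fa(y_1,t)\partial_{y_1}^2$. Let
\[
\omega(e,t)=2\|w(s)\|\operatorname{erf}\big(e/\sqrt{8\lambda(t-s)}\big).
\]
This function is concave in $e>0$ and solves $\omega_t=2\lambda\omega_{ee}$. So $\omega(x_1-y_1,t)$ is a supersolution, and it dominates on the parabolic boundary. By the maximum principle, applied to $\pm w$, the function $w(y_2)$ has a Lipschitz constant $L\lesssim\|w(s)\|(y_2-s)^{-1/2}$. For later times, compare $\pm(w-w(y))$ with the supersolution $L((x-y)_1^2+2(x-y)_2)^{1/2}$.

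$ii)$ Let $\fa_n\in[\lambda,1]$ be smooth and converge uniformly to $\fa$. Let $\phi_n$ solve $\partial_2\phi_n+\fa_n\partial_1^2\phi_n=0$ with a smooth terminal value $\phi_n(t)=\psi$, where $\|\psi\|\le1$. Then
\[
\int Z(t)\psi=\int Z(s)\phi_n(s)+\iint g\phi_n+\iint(\fa-\fa_n)Z\,\partial_1^2\phi_n .
\]
Multiplying the equation for $\phi_n$ by $\partial_1^2\phi_n$ bounds $\partial_1^2\phi_n$ in $L^2$, so the last term tends to zero. By the maximum principle and part i), $\phi_n(s)$ is admissible in the supremum. Taking the supremum over $\psi$ proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lsum}]
Let $P_j$ be the Taylor polynomial of $D_j$ at $x$ of degree less than $\gamma$. Its coefficient of order $k$ is $\lesssim2^{j(|k|-\gamma)}$, so $P=\sum_jP_j$ converges. Write $d=d(x,y)$. If $2^{-j}\ge d$, Taylor's formula gives
\[
|D_j(y)-P_j(y)|\lesssim\sum_{\gamma<|k|\le4}d^{|k|}2^{j(|k|-\gamma)} .
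\]
If $2^{-j}<d$, then
\[
|D_j(y)|+|P_j(y)|\lesssim2^{-j\alpha}d^{\gamma-\alpha}+\sum_{|k|<\gamma}d^{|k|}2^{j(|k|-\gamma)} .
\]
Both geometric series sum to $O(d^\gamma)$.
\end{proof}

\end{document}
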